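\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SD}{\mathsf{D}}
\newcommand{\pt}{\mathrm{pt}}
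\newcommand{\id}{\mathrm{id}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\tms}{\widetilde{\mathrm{ms}}}
\DeclareMathOperator{\ms}{ms}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator*{\colim}{colim}

\title{Sheaf quantization of $C^0$-Lagrangians \\ and an Arnold-type theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a sheaf quantization of every closed exact $C^0$-Lagrangian in the cotangent bundle of a closed manifold. Here $C^0$-Lagrangians are taken in the local sense of Humili\`ere--Leclercq--Seyfaddini, so neither a global symplectic homeomorphism nor a continuous Legendrian lift is assumed. We deduce that the Arnold-type theorem of Asano--Ike holds for any pair of them. We also show that they are homotopy equivalent to the base, and that $\bR^{2n}$ contains none.
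\end{abstract}

\section{Introduction}

Microlocal sheaf theory~\cite{KS90} attaches to a closed exact Lagrangian in a cotangent bundle an object of the Tamarkin category, called its sheaf quantization~\cite{Tam18,GKS,Gui23}. Asano and Ike~\cite{AI22} proved that this category is complete for the interleaving distance. In this way they quantized the image of such a Lagrangian under a Hamiltonian homeomorphism, and proved an Arnold-type theorem for it. In this paper, we extend their theorem to all closed exact $C^0$-Lagrangians.

\subsection{Our results}

Let $M$ be a closed connected manifold of dimension $n\ge1$, let $\pi\colon T^*M\to M$ be its cotangent bundle with Liouville form $\alpha$ and zero-section $0_M$, and let $\bfk$ be a field. An injective map from an open subset of a symplectic $2n$-manifold to $T^*M$ is a \emph{$C^0$-symplectic embedding} if it is a locally uniform limit of smooth symplectic embeddings. Following~\cite{HLS}, a \emph{closed $C^0$-Lagrangian} is a non-empty compact connected set $\Lambda\subset T^*M$ that has a \emph{chart} at each $p\in\Lambda$. A chart is a $C^0$-symplectic embedding $\chi\colon\Omega\to T^*M$ of a neighborhood of $0\in T^*\bR^n$ with $\chi(0)=p$ and $\chi^{-1}(\Lambda)=\Omega\cap0_{\bR^n}$.

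The smooth approximations of different charts are unrelated, so there is no given sequence of closed Lagrangians to which completeness could be applied. Moreover, $\alpha$ need not have continuous local primitives on $\Lambda$, as one sees by applying the twist $(r,\vartheta)\mapsto(r,\vartheta+r^{-3})$ to a line through the origin of the plane.

We first quantize a single chart. We write $\cT(X)$ for the Tamarkin category of a manifold $X$ and $\ms(F)\subset T^*X$ for the reduced microsupport. For $A\subset T^*X$, let $\cT_A(X)$ consist of the objects for which $\ms(F)$ is a compact subset of $A$.

\begin{theorem}[see Theorem~\ref{thm:local}]\label{thm:local-intro}
Let $\chi\colon\Omega\to T^*\bR^n$ be a $C^0$-symplectic embedding of a neighborhood of $0\in T^*\bR^n$. For a small open ball $B$ around $0$, there is an equivalence $Q\colon\cT_B(\bR^n)\to\cT_{\chi(B)}(\bR^n)$ with $\ms(QF)=\chi(\ms F)$.
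\end{theorem}

On overlaps, the resulting local quantizations of $\Lambda$ differ by shifts of action and degree. The shifts of action define a \emph{Liouville class} $\lambda_\bfk(\Lambda)\in H^1(\Lambda;\bR)$, which equals $[\alpha|_\Lambda]$ if $\Lambda$ is smooth. We call $\Lambda$ \emph{exact} if $\lambda_\bfk(\Lambda)=0$ for every field $\bfk$. This holds in each of the following cases (see Proposition~\ref{prop:liouville}).
\begin{itemize}
\item[(a)] $H^1(\Lambda;\bR)=0$.
\item[(b)] $\Lambda=\psi(L)$, where $L$ is a smooth closed connected Lagrangian, $\psi=\lim\psi_\nu$ is a $C^0$-symplectic embedding of a neighborhood of $L$, and each $\psi_\nu(L)$ is exact.
\end{itemize}
Case (b) contains the images of closed exact Lagrangians under Hamiltonian homeomorphisms, and under all homeomorphisms that are $C^0$-limits of exact symplectomorphisms. Next, we glue the local quantizations.

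\begin{theorem}[see Theorem~\ref{thm:SQ}]\label{thm:SQ-intro}
Let $\Lambda\subset T^*M$ be a closed exact $C^0$-Lagrangian.
\begin{enumerate}
\item There is an object $F_\Lambda\in\cT(M)$ with $\ms(F_\Lambda)=\Lambda$ that is simple along $\Lambda$ and at finite interleaving distance from $\bfk_{M\times[0,\infty)}$. It is unique up to translation and isomorphism.
\item The projection $\Lambda\to M$ is a homotopy equivalence.
\end{enumerate}
\end{theorem}

Applying (ii) to $\bR^{2n}=T^*\bR^n\subset T^*S^n$ gives a $C^0$-version of Gromov's theorem~\cite{Gro85}.

\begin{corollary}
No closed $C^0$-Lagrangian $\Lambda\subset\bR^{2n}$ is exact. In particular $H^1(\Lambda;\bR)\neq0$, and $\Lambda$ is not a sphere if $n\ge2$.
\end{corollary}

Finally, two closed exact $C^0$-Lagrangians have, through their quantizations, a finite set of spectral invariants $\Spec(\Lambda_0,\Lambda_1)\subset\bR$, which is well defined up to shift. For a compact set $A\subset M$, let $\cl(A)$ be the largest $m$ such that some product of $m$ classes of positive degree in $H^*(M;\bfk)$ is non-zero on every neighborhood of $A$, with $\cl(\emptyset)=-1$. Thus $\cl(M)$ is the cup-length, and $A$ is cohomologically non-trivial in $M$ exactly when $\cl(A)\ge1$. Our main result is the following.

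\begin{theorem}[see Section~\ref{sec:arnold}]\label{thm:arnold}
Let $\Lambda_0,\Lambda_1\subset T^*M$ be closed exact $C^0$-Lagrangians. Then
\[
\#\Spec(\Lambda_0,\Lambda_1)\cdot\bigl(\cl(\pi(\Lambda_0\cap\Lambda_1))+1\bigr)\ \ge\ \cl(M)+1 .
\]
In particular, $\Lambda_0\cap\Lambda_1\ne\emptyset$. If $\#\Spec(\Lambda_0,\Lambda_1)\le\cl(M)$, then $\pi(\Lambda_0\cap\Lambda_1)$ is cohomologically non-trivial in $M$, and so $\Lambda_0\cap\Lambda_1$ is infinite.
\end{theorem}

Take $\Lambda_0=0_M$ and $\Lambda_1=\varphi(L)$, with $L$ smooth and exact and $\varphi$ a Hamiltonian homeomorphism in the sense of Oh--M\"uller. Then our spectral invariants agree with those of Asano--Ike (Proposition~\ref{prop:compare}), and the last assertion becomes \cite[Thm.~1.4]{AI22}. The condition on $\#\Spec$ cannot be dropped, by \cite[Prop.~1.2]{BHS22}. Neither can exactness, as the graph of a nowhere vanishing closed $1$-form shows.

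We do not know whether $\lambda_\bfk(\Lambda)$ can depend on $\bfk$. It does not when $\Lambda$ is the image of a smooth Lagrangian under one $C^0$-symplectic embedding. For $\bfk=\bF_2$, the proofs of Theorems~\ref{thm:SQ-intro}(i) and~\ref{thm:arnold} use only the vanishing of $\lambda_{\bF_2}$.

\subsection{Related work}

The Arnold-type principle is due to Buhovsky--Humili\`ere--Seyfaddini, who proved it in~\cite{BHS22} for the image of $0_M$ under a $C^0$-limit of Hamiltonian diffeomorphisms. Theorem~\ref{thm:arnold} contains this result too. Its last step is a sheaf version of the Lusternik--Schnirelmann argument used in~\cite{BHS22,AI22}. Completeness of the interleaving distance was proved independently by Guillermou--Viterbo~\cite{GV}.

Jannaud~\cite{Jan} studied Lagrangian barcodes under global $C^0$-limits of symplectomorphisms. Membrez--Opshtein~\cite{MO} proved the $C^0$-rigidity of the area and Maslov classes of smooth Lagrangians. More recently, Asano--Ike--Kuo--Li~\cite{AIKL} quantized contact homeomorphisms of cosphere bundles, and Charfi--Trifa~\cite{CT} studied limits of exact Lagrangians whose primitives converge. The limit objects in these works come from a global smooth approximation.

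For smooth Lagrangians, Theorem~\ref{thm:SQ-intro}(i) is due to Guillermou~\cite{Gui23}, and (ii) to Abouzaid~\cite{Abo} and Kragh~\cite{Kra}. We follow the outline of Guillermou's proof: glue microlocally, form a double, widen it, and restrict to $t=+\infty$. However, we cannot glue on the contactization of $T^*M$, since $\Lambda$ may have no continuous lift to it. We glue on $T^*M$ itself, modulo small energy. The idea of working modulo small energy and then lifting appears in Tamarkin~\cite{Tam15} and Ike--Kuwagaki~\cite{IK}; see also~\cite{KZ} for the underlying algebra. The exchange of two factors in Section~\ref{sec:local} is modeled on the use of $\varphi\times\varphi^{-1}$ in~\cite{BHS21}.

\subsection{Organization}

Section~\ref{sec:prelim} reviews the Tamarkin category and gives a cut-off lemma. Section~\ref{sec:local} proves Theorem~\ref{thm:local-intro}. In Section~\ref{sec:reduction}, we show that the Tamarkin category modulo small energy is local on $T^*M$. Section~\ref{sec:liouville} defines simple objects and the Liouville class. We prove Theorem~\ref{thm:SQ-intro} in Section~\ref{sec:SQ} and Theorem~\ref{thm:arnold} in Section~\ref{sec:arnold}.

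\section{Tamarkin category and microlocal cut-off}\label{sec:prelim}

In this section, we fix notation and collect the results that we use. Categories are $\infty$-categories, regarded as small in a larger universe when necessary. We write $\SD(\bfk)$ for the unbounded derived category, $\Hom$ for the complex of morphisms, and $\Hom^j$ for its cohomology. See \cite{Tam18,GS14} for the Tamarkin category and \cite{KSZ} for its $\infty$-categorical form.

\subsection{Microsupports and interleaving distance}

The category $\cT(X)$ is the left orthogonal of the sheaves on $X\times\bR_t$ that are microsupported in $\{\tau\le0\}$. Convolution in $t$ makes $\cT=\cT(\pt)$ a symmetric monoidal category with unit $\one=\bfk_{[0,\infty)}$, acting on $\cT(X)$. We denote this action by $\otimes$, and the external product combined with convolution by $\boxtimes$. We set $\one_X=\bfk_{X\times[0,\infty)}$, and $F_x\in\cT$ is the restriction of $F$ to $\{x\}\times\bR$.

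Let $T_c$ be the translation by $c$ in $t$, and let $\tau_c\colon F\to T_cF$ be the canonical morphism for $c\ge0$. We also write $T_f$ for the translation by a smooth function $f$ on $X$. The enriched morphism object $\uHom(F,G)\in\cT$ satisfies $\Hom(\one,T_c\uHom(F,G))=\Hom(F,T_cG)$.

An object is \emph{$\delta$-torsion} if its morphism $\tau_\delta$ is zero. An extension of a $\delta$-torsion object by a $\delta'$-torsion object is $(\delta+\delta')$-torsion. Since $F=\colim_{\delta\to0}T_{-\delta}F$, an object that is $\delta$-torsion for all $\delta>0$ is zero. Let $d$ be the interleaving pseudo-distance, and write $F=\lim F_\nu$ if $d(F_\nu,F)\to0$. A morphism with $\delta$-torsion cone gives an $O(\delta)$-interleaving, and the morphisms of a $\delta$-interleaving have $O(\delta)$-torsion cones \cite[\S\S3--4]{AI22}.

Let $\tms(F)\subset T^*X\times\bR$ be the set of $((x;\xi),t)$ such that $(x,t;\xi,1)$ lies in the microsupport of $F$. Let $\ms(F)$ be the closure of its projection to $T^*X$. Both satisfy the triangle inequality. We use the following facts.

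\begin{itemize}
\item[(F1)] For compact $Z$, the category $\cT_Z(X)$ is presentable and stable under colimits and the action of $\cT$. Over an open ball $O\subset X$, an object $F$ vanishes if $\ms(F)\cap T^*O=\emptyset$. It is in the image of the fully faithful pull-back from $\cT$ if $\ms(F)\cap T^*O\subset0_O$ \cite{GS14,KSZ}.
\item[(F2)] If $\ms(F)$ and $\ms(G)$ are disjoint and proper over $X$, then $\Hom(F,G)=0$ \cite{Tam18}, \cite[\S4]{GS14}.
\item[(F3)] Each $\varphi\in\Ham_c(T^*X)$ defines a $\cT$-linear autoequivalence $K^\varphi$ of $\cT(X)$, compatibly with composition. It preserves compactness of supports, and moves objects by at most the Hofer norm of $\varphi$. It transforms $\tms$ by a lift $(p,t)\mapsto(\varphi(p),t+u(p))$, where $du=\alpha-\varphi^*\alpha$. The same holds with parameters. For the flow $\phi^H_s$ of a function $H$, we write $K^{sH}$; the objects $K^{sH}F$ form an object of $\cT(X\times\bR_s)$ on whose $\ms$ the coordinate $\sigma$ dual to $s$ equals $-H$ \cite{GKS,AI20,AI22}.
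\item[(F4)] Let $\cH\in\cT(X\times\bR_s)$ satisfy $\ms(\cH)\subset\{-\delta\le\sigma\le0\}$. Then the restriction from its sections over $s\in[0,1]$ to the slice $\cH_0$ is an isomorphism. The resulting natural $\cT$-linear \emph{continuation morphism} $\cH_0\to\cH_1$ has $\delta'$-torsion cone for all $\delta'>\delta$ \cite[Prop.~4.3]{AI20}.
\item[(F5)] If $F=\lim F_\nu$, then each point of $\tms(F)$ is the limit of a sequence of points of $\tms(F_\nu)$ \cite[\S6]{GV}.
\end{itemize}

For $P\in\cT$ and $c\in\bR$, set
\[
\gr_cP=\colim_{\eps\to0}\Cone\bigl(\Hom(\one,T_{c-\eps}P)\to\Hom(\one,T_cP)\bigr)=(\Gamma_{[-c,\infty)}P)_{-c}.
\]
This vanishes if $-c\notin\tms(P)$. For $V,W\in\SD(\bfk)$, the complex $\Hom(V\otimes\one,W\otimes T_c\one)$ is $\Hom(V,W)$ if $c\ge0$, and is zero otherwise.

\begin{lemma}\label{lem:finite}
Suppose that $\gr_cP=0$ for all but finitely many $c$. Then $P$ is a finite extension of the objects $\gr_cP\otimes T_{-c}\one$. Hence $\Hom(\one,T_aP)$ is a finite extension of the $\gr_cP$ with $c\le a$.
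\end{lemma}

\begin{proof}
The sheaf $P$ is microsupported in $\{\tau\ge0\}$, and by assumption it is locally constant outside a finite set. So it is a finite extension of a constant sheaf and of sheaves $W\otimes\bfk_{[a,\infty)}$. Convolution with $\one$ fixes $P$ and kills the constant sheaf. Applying $\gr_c$ identifies the coefficients $W$.
\end{proof}

\subsection{Two finiteness conditions}

An object is \emph{bounded} if, for every $\delta>0$, its morphism $\tau_\delta$ factors through an object with compact support in $X\times\bR$. Equivalently, every $\tau_\delta$ vanishes in the quotient by such objects. Hence bounded objects are stable under cones, retracts, limits for $d$, and the functors $K^\varphi$.

A \emph{finite barcode} is a finite direct sum of objects $\bfk_{[a,b)}[j]\in\cT$ with $a<b\le\infty$. An object $F$ is \emph{tame} if $(K^\varphi F)_x$ is a limit of finite barcodes for all $\varphi$ and $x$. Tame objects are stable under shifts, translations, limits, and the $K^\varphi$. They are also stable under cones, because a morphism between limits of finite barcodes is approximated by morphisms between finite barcodes.

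Let $f\ge0$ be smooth with compact support. Then $T_f\one_X$ is tame. Indeed, after a $C^\infty$-small change of $\varphi$, the sheaf $K^\varphi T_f\one_X$ is simple along the lift of a smooth Lagrangian transverse to $T_x^*X$, so its restriction to $x$ is a finite barcode. Hence the \emph{eye}
\[
E_f=\bfk_{\{0\le t<f(x)\}}=\fib(\one_X\to T_f\one_X)
\]
is tame and bounded.

\subsection{Cut-off}

\begin{lemma}\label{lem:cutoff}
Let $H\colon T^*X\to[0,1]$ be smooth with compact support, and let $\eps>0$. There are natural $\cT$-linear morphisms $F\to K^{\eps H}F\to T_\eps F$ with composite $\tau_\eps$. With $A=\ms(F)\cup\phi^H_\eps(\ms F)$, the reduced microsupports of their cones lie in $A\cap\supp H$ and $A\cap\supp(1-H)$, respectively.
\end{lemma}

We denote the first cone by $C^\eps_HF$.

\begin{proof}
The family $T_{s_2}K^{(s_1-s_2)H}F$ has $\sigma_1,\sigma_2\le0$. By (F4), its sections over $[0,\eps]^2$ form the object $F$. So continuation along two sides of the square equals continuation along the diagonal, which is $\tau_\eps$. This defines the two morphisms, and both cones have $\ms$ in $A$.

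Take a smooth $g\colon\bR_u\to[0,\eps]$ with $g=0$ for $u\le0$ and $g(1)=\eps$. The cones of $F\to K^{g(u)H}F$ form an object of $\cT(X\times\bR_u)$ that vanishes for $u<0$. Over the complement of $\supp H$, the coordinate dual to $u$ vanishes on its microsupport. By involutivity \cite[Prop.~6.5.2, Thm.~6.5.4]{KS90}, this part of the microsupport is a union of $u$-lines, so it is empty. Non-characteristic restriction to $u=1$ gives the first estimate. The second follows in the same way from the family $T_{g(u)}K^{(\eps-g(u))H}F$.
\end{proof}

\begin{remark}\label{rem:twist}
For $b\in H^2(M;\bfk^\times)$, let $\cT(M;b)$ be the Tamarkin category of $b$-twisted sheaves \cite[Ch.~19]{KS06}. It is glued from the categories $\cT(O_i)$ of a good cover by a \v{C}ech cocycle representing $b$. Facts (F1), (F2), (F4), and (F5) are proved locally on $M$, so they persist. For small $\eps$, the kernel of $K^{\eps H}$ is supported over a tubular neighborhood of the diagonal, where the two pull-backs of $b$ are canonically identified. It therefore acts on $\cT(M;b)$, and Lemma~\ref{lem:cutoff} holds for small $\eps$. Twisted sheaves are needed only to remove an obstruction when $\bfk\neq\bF_2$.
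\end{remark}

\section{Sheaf quantization of local symplectic homeomorphisms}\label{sec:local}

In this section, we prove the following precise form of Theorem~\ref{thm:local-intro}. Let $B_r\subset T^*\bR^n$ be the open ball of radius $r$ around $0$.

\begin{theorem}\label{thm:local}
Let $\chi=\lim\chi_\nu$ be a $C^0$-symplectic embedding of a neighborhood of $\overline{B_{3r}}$ into $T^*\bR^n$. There are an open ball $B$ around $0$, depending only on $r$, and a $\cT$-linear equivalence $Q\colon\cT_B(\bR^n)\to\cT_{\chi(B)}(\bR^n)$ with $\ms(QF)=\chi(\ms F)$.

Moreover, along a subsequence there are functors $Q_\nu=T_{c_\nu}K^{\varphi_\nu}[j_\nu]$, with $\varphi_\nu=\chi_\nu$ on $B_{3r}$, such that $QF=\lim Q_\nu F$ and $Q^{-1}G=\lim Q_\nu^{-1}G$. In particular, $Q$ and $Q^{-1}$ preserve boundedness and tameness.
\end{theorem}

The key is the following estimate. It requires no control of $\theta$ outside a ball.

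\begin{proposition}\label{prop:small}
There is a closed ball $Z\subset B_r$ around $0$ with the following property. Suppose that $\theta\in\Ham_c(T^*\bR^n)$ moves each point of $B_{2r}$ by at most $\delta$, where $\delta>0$ is small enough. Then, for some $c\in\bR$ and $j\in\bZ$, there is a $\cT$-linear natural transformation $T_c[j]\to K^\theta$ of functors $\cT_Z(\bR^n)\to\cT(\bR^n)$ whose cones are $O(\delta)$-torsion. All constants depend only on $r$.
\end{proposition}

\begin{proof}
\emph{Step 1: exchange of factors.} Let $\rho_s$ be the rotation of $\bR^n\times\bR^n$ through the angle $\pi s/2$, so that $\rho_1(x,y)=(y,-x)$. Let $q$ be the quadratic Hamiltonian of its cotangent lift. For $F,G\in\cT_{B_r}(\bR^n)$, consider the family
\[
\cH_s=(\rho_{-s})_*(K^\theta\boxtimes\id)(\rho_s)_*(G\boxtimes F).
\]
It has $\cH_0=K^\theta G\boxtimes F$ and $\cH_1=G\boxtimes K^\theta F$. On $\ms(\cH)$, the coordinate $\sigma$ is, up to sign, a value of $q\circ(\theta\times\id)-q$ on the ball of radius $\sqrt2\,r$. Thus $|\sigma|\le\delta_0$ with $\delta_0=O(\delta)$. Applying (F4) to $T_{\delta_0s}\cH_s$, we obtain a natural $\cT$-linear morphism with $O(\delta)$-torsion cone:
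\begin{equation}\label{eq:swap}
K^\theta G\boxtimes F\longrightarrow T_{\delta_0}G\boxtimes K^\theta F .
\end{equation}

\emph{Step 2: the image of an eye.} Fix a radial bump function $f$ that equals its maximum $h>0$ near $0$ and is strictly decreasing along rays where $0<f<h$. Choose it so that $E=E_f$ lies in $\cT_{B_r}(\bR^n)$. The sheaf $E$ is $h$-torsion. Since $\{a\le t<f(x)\}$ is connected and non-empty for $0\le a<h$, we have
\begin{equation}\label{eq:eye}
\Hom^0(E,T_aE)=\bfk\cdot\tau_a\neq0\qquad(0\le a<h).
\end{equation}
Both properties also hold for $S=K^\theta E$.

Put $F=G=E$ in \eqref{eq:swap} and restrict the second variable to $0$. We find that $S\otimes\bfk_{[0,h)}\simeq S\oplus T_hS[-1]$ is $O(\delta)$-close to $E\otimes S_0$. By tameness, $S_0$ is $\delta$-close to a finite barcode. Hence, for some $\delta_1=O(\delta)$, the morphism $\tau_{\delta_1}(S)$ factors through a finite sum of objects $E\otimes\bfk_{[a,b)}[j]$. By \eqref{eq:eye} for $S$, it factors through one of them.

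That summand is $(b-a)$-torsion if $b<\infty$, so $b-a+\delta_1\ge h$. The morphism $\tau_{\delta_1}(\bfk_{[a,b)})$ factors through $\bfk_{[a,b+\delta_1)}$, and $E\otimes\bfk_{[a,b+\delta_1)}$ is a sum of at most two shifted translates of $E$. Using \eqref{eq:eye} again, we factor $\tau_{2\delta_1}(S)$ as
\[
S\xrightarrow{u}E'\xrightarrow{v}T_{2\delta_1}S,
\]
where $E'$ is a shifted translate of $E$. Omit translations from the notation. By \eqref{eq:eye}, $uv$ is a multiple of $\tau_{2\delta_1}(E')$. For small $\delta$ we have $vuvu=\tau_{4\delta_1}(S)\ne0$, so the multiple is $1$. Thus $(u,v)$ is an interleaving, and $v$ has $O(\delta)$-torsion cone.

Compose $v$ with \eqref{eq:swap} for $G=E$. For suitable $c$ and $j$, we get a natural morphism with $O(\delta)$-torsion cone
\begin{equation}\label{eq:withE}
E\boxtimes\Phi_0F\longrightarrow E\boxtimes\Phi_1F,\qquad\Phi_0=T_c[j],\quad\Phi_1=K^\theta .
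\end{equation}

\emph{Step 3: cancellation of the eye.} Set $\eta=h/4$. Choose $H$ as in Lemma~\ref{lem:cutoff} with $\phi^H_\eta(0)\ne0$, and let $Z$ be so small that $\phi^H_\eta$ displaces it. By (F2), all complexes of morphisms from $\cT_Z$ to $\cT_{\phi^H_\eta(Z)}$ vanish. Hence the $\cT$-linear transformation $\id\to K^{\eta H}$ is zero on $\cT_Z$, and so is the transformation $\tau_\eta$.

Let $J\subset\bR^n$ be a radial segment, identified with $[\eta,3\eta]$ by $s=f(x)$. The sheaf $E|_J$ is the fiber of $\bfk_{\{t\ge0\}}\to\bfk_{\{t\ge s\}}$, and this morphism factors through $\tau_\eta$. So on $\cT_Z$ we have natural splittings
\[
E|_J\boxtimes\Phi_iF\simeq(\bfk_{\{t\ge0\}}\boxtimes\Phi_iF)\oplus(\bfk_{\{t\ge s\}}\boxtimes\Phi_iF)[-1].
\]
Write the restriction of \eqref{eq:withE} to $J$ as a matrix. By adjunction for $J\to\pt$, the entry from the first summand to the second corresponds to a morphism $\Phi_0F\to T_\eta\Phi_1F[-1]$. Its restriction to $s=2\eta$ is the composite of that morphism with $\tau_\eta$, so it is zero. After the change of variable $t\mapsto t-s$, the same argument applies to the other off-diagonal entry. Therefore the matrix is diagonal at $s=2\eta$. Its first entry is a natural transformation $\Phi_0\to\Phi_1$ whose cones are summands of $O(\delta)$-torsion objects.
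\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
A symplectic embedding of a closed ball into $\bR^{2n}$ extends to a compactly supported Hamiltonian diffeomorphism. Let $\varphi_\nu$ extend $\chi_\nu|_{\overline{B_{3r}}}$. By degree theory, $\chi_\nu(B_{3r})$ contains a fixed neighborhood of $\chi(\overline{B_{2r}})$ for large $\nu$. Since $\chi$ is injective, $\varphi_\nu^{-1}\varphi_{\nu'}\to\id$ uniformly on $B_{2r}$. Pass to a subsequence such that $\varphi_\nu^{-1}\varphi_{\nu+1}$ moves $B_{2r}$ by at most $2^{-\nu}$.

Proposition~\ref{prop:small} gives shifted translates $Q_\nu$ of $K^{\varphi_\nu}$, and transformations $Q_\nu\to Q_{\nu+1}$ on $\cT_Z$ with $O(2^{-\nu})$-torsion cones. As in the completeness theorem of \cite{AI22,GV}, put $Q=\colim Q_\nu$. This functor is $\cT$-linear and preserves colimits. The cone of $Q_\nu F\to QF$ is a telescope of $O(2^{-\nu})$-torsion objects, so it is $O(2^{-\nu})$-torsion. By (F5), $\ms(QF)\subset\chi(\ms F)$.

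By naturality, the composite $\uHom(F,F')\to\uHom(QF,QF')\to\uHom(Q_\nu F,QF')$ equals
\[
\uHom(F,F')\simeq\uHom(Q_\nu F,Q_\nu F')\to\uHom(Q_\nu F,QF').
\]
So the cone of $\uHom(F,F')\to\uHom(QF,QF')$ is $O(2^{-\nu})$-torsion for all $\nu$. It vanishes, and $Q$ is fully faithful.

Let $B$ be the interior of $Z$, and let $G\in\cT_{\chi(B)}(\bR^n)$. For large $\nu$, the object $F_\nu=Q_\nu^{-1}G$ lies in $\cT_Z$, and $G=\lim QF_\nu$. Let $R$ be the right adjoint of $Q$. The cone of the counit $QR\to\id$ commutes with the $T_c$ and $\tau_c$, and it kills each $QF_\nu$. Hence it kills $G$, so $G\simeq QF$ with $F=RG$. Since $Q$ is an isometry, $F=\lim F_\nu$. Then $\ms(F)\subset\chi^{-1}(\ms G)$ by (F5), which completes the proof.
\end{proof}

\section{Reduction modulo small energy}\label{sec:reduction}

In this section, we construct a sheaf of categories on $T^*M$. It depends only on the $\cT$-linear structure and on reduced microsupports, so the functors $Q$ will act on it.

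\subsection{The reduced category}

The functor $c\mapsto T_c\one$ extends to a symmetric monoidal functor from the derived category of $\bR$-graded modules over the monoid algebra $\bfk[T^a\mid a\ge0]$ to $\cT$. The quotient ring by $T^\eps$ is sent to a commutative algebra
\[
A_\eps=\Cone(\tau_\eps\colon T_{-\eps}\one\to\one).
\]
There are algebra morphisms $A_\eps\to A_{\eps'}$ for $\eps'\le\eps$, and $\tau_c$ is zero on $A_\eps$-modules for $c\ge\eps$.

Let $\cC_\eps$ be the category of $A_\eps$-modules $Y$ in $\cT(M;b)$ such that $\ms(Y)$ is compact and $Y\otimes_{A_\eps}A_{\eps'}$ is bounded for all $\eps'\le\eps$. Set
\[
\cC=\colim_{\eps\to0}\cC_\eps,
\]
the colimit being taken along base change. This category is stable and idempotent complete, and $\tau_c=0$ in it for all $c>0$. We define $\cC(\pt)$ from $\cT$ in the same way.

Base change does not enlarge $\ms(Y)$, by (F1). It does not shrink it either, because $Y$ is a finite extension of translates of $Y\otimes_{A_\eps}A_{\eps/j}$ for each integer $j\ge1$. So $\ms$ is defined on $\cC$, and the functors $\cC_\eps\to\cC$ are conservative. We write $\cC_A$ for the subcategory of objects with $\ms$ in $A$.

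We call $F\in\cT(M;b)$ \emph{admissible} if $F\otimes A_\eps\in\cC_\eps$ for some $\eps$, and we denote its image by $\mu F\in\cC$. By construction,
\begin{equation}\label{eq:gr}
\Hom_\cC(\mu F,T_c\mu G)=\gr_c\uHom(F,G).
\end{equation}
In particular, in $\cC(\pt)$, where we omit $\mu$,
\begin{equation}\label{eq:point}
\Hom(V\otimes\one,W\otimes T_c\one)=
\begin{cases}\Hom(V,W)&(c=0),\\0&(c\ne0).\end{cases}
\end{equation}

\begin{lemma}\label{lem:support}
Let $Y,Y'\in\cC$.
\begin{enumerate}
\item If $\ms(Y)\cap\ms(Y')=\emptyset$, then $\Hom(Y,Y')=0$.
\item If open sets $U_1,U_2$ cover $\ms(Y)$, there is an exact triangle $Y_1\to Y\oplus T_\eps Y[-1]\to Y_2$ with $Y_i\in\cC_{U_i}$ and $\eps>0$.
\item If $U$ is an open set containing $\ms(Y')\cap\ms(Y)$, every morphism $Y'\to Y$ factors through an object of $\cC_U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply (F2) to the bar resolution of a module representing $Y$.

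(ii) Choose $H$ with $\ms(Y)\cap\supp H\subset U_1$ and $\ms(Y)\cap\supp(1-H)\subset U_2$. Since Lemma~\ref{lem:cutoff} is $\cT$-linear, it applies to modules. For small $\eps$, its two cones lie in $\cC_{U_1}$ and $\cC_{U_2}$. The cone of $\tau_\eps=0$ is an extension of them.

(iii) Apply (ii) with $U_1=U$ and $U_2$ the complement of $\ms(Y')$. By (i), the morphism $Y'\to Y\oplus T_\eps Y[-1]$ lifts to $Y_1$.
\end{proof}

\subsection{Descent}

For a compact set $K\subset T^*M$, let $\cN_K=\cC_{T^*M\setminus K}$, and let $\cM(K)$ be the idempotent completion of $\cC/\cN_K$. We use two standard facts. First, if $Y\in\cM(K)$, then $Y\oplus Y[1]$ comes from $\cC$, being the cone of an idempotent. Second, for a stable subcategory $\cC'$, the functor $\cC'/(\cC'\cap\cN_K)\to\cC/\cN_K$ is fully faithful if every morphism from $\cC'$ to $\cN_K$ factors through $\cC'\cap\cN_K$ \cite[\S10.2]{KS06}.

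\begin{proposition}\label{prop:sheaf}
\begin{enumerate}
\item There is a sheaf of categories $\cM$ on $T^*M$ whose germs along each compact set $K$ form $\cM(K)$.
\item If $U\supset K$ is open, then $\cM(K)$ is the idempotent completion of $\cC_U/\cC_{U\setminus K}$.
\item For a compact set $\Lambda$, let $\cM_\Lambda\subset\cM$ be the subsheaf of objects that vanish outside $\Lambda$, regarded as a sheaf on $\Lambda$. Its category of global sections is $\cC_\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We have $\cM(\emptyset)=0$, and $\cM(K)$ is the colimit of the $\cM(K')$ over the compact neighborhoods $K'$ of $K$. By \cite[Thm.~7.3.4.9]{Lur}, it remains to show that
\[
\cM(K)\simeq\cM(K_1)\times_{\cM(K_1\cap K_2)}\cM(K_2)\qquad\text{for }K=K_1\cup K_2 .
\]
By Lemma~\ref{lem:support}(iii), every morphism between $\cN_{K_1}$ and $\cN_{K_2}$, in either direction, factors through $\cN_K$. So their images in $\cC/\cN_K$ are mutually orthogonal. By Lemma~\ref{lem:support}(ii), they generate $\cN_{K_1\cap K_2}$ as a thick subcategory.

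Now pass to Ind-categories. The functors $\cM(K)\to\cM(K_1)$ and $\cM(K_2)\to\cM(K_1\cap K_2)$ become localizations. By the preceding paragraph, both kernels are identified with $\mathrm{Ind}(\cN_{K_1}/\cN_K)$. Hence the square of Ind-categories is cartesian. Its functors preserve colimits and compact objects, so the square of compact objects is cartesian too.

(ii) Full faithfulness follows from Lemma~\ref{lem:support}(iii) for the open set $U\setminus K$. Surjectivity up to retracts follows from Lemma~\ref{lem:support}(ii) for $U$ and $T^*M\setminus K$.

(iii) Let $K$ be a compact neighborhood of $\Lambda$. The global sections are the objects $Y\in\cM(K)$ that vanish at each point of $K\setminus\Lambda$. The functor $\cC_\Lambda\to\cM(K)$ is fully faithful by Lemma~\ref{lem:support}(i). Any such $Y$ is a retract of some $Y'\in\cC$ with $\ms(Y')\cap K\subset\Lambda$. Apply Lemma~\ref{lem:support}(ii) to $Y'$ with $U_1=\mathrm{Int}\,K$ and $U_2=T^*M\setminus K$. Then $Y_1\in\cC_\Lambda$, and $Y$ is a retract of $Y_1$ in $\cM(K)$. We conclude since $\cC_\Lambda$ is idempotent complete.
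\end{proof}

Our spaces are finite-dimensional manifolds, so equivalences of sheaves can be checked on stalks.

\begin{proposition}\label{prop:zero}
Let $b=0$. The functor $e\colon P\mapsto\one_M\otimes P$ identifies $\cM_{0_M}$ with the constant sheaf with stalk $\cC(\pt)$. If $Y\in\cC$ and $\ms(Y)\cap T^*O\subset0_M$ for a neighborhood $O$ of $x$, then the germ of $Y$ at $z=(x;0)$ is $e(Y_x)$.
\end{proposition}

\begin{proof}
Let $\cC'$ consist of the objects $Y$ as in the statement, for varying $O$, and let $\cN'=\cC'\cap\cN_{\{z\}}$. By Lemma~\ref{lem:support}(iii) for the complement of $T_x^*M$, the functor $\cC'/\cN'\to(\cM_{0_M})_z$ is fully faithful. It is also surjective up to retracts. Indeed, suppose that $\ms(Y)\subset0_M$ near $z$. Apply Lemma~\ref{lem:support}(ii), with $U_1$ the complement of the compact set $(\ms(Y)\cap T_x^*M)\setminus\{z\}$ and $U_2$ the complement of $z$. Then $Y_1\in\cC'$, and $Y$ is a retract of $Y_1$ at $z$.

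It remains to show that $Y\mapsto Y_x$, which is a left inverse of $e$, is an equivalence $\cC'/\cN'\to\cC(\pt)$. Take $f\colon M\to[0,1]$ supported in a small ball $O$ and equal to $1$ near $x$. Put $Y_f=\fib(Y\to T_fY)$. This depends functorially on $Y|_O$. Modulo $\cN'$ it is the fiber of $\tau_1=0$, so the natural morphism $Y_f\to Y$ is a split epimorphism in $\cC'/\cN'$.

By (F1), $Y_f\simeq e(Y_x)_f$ for small $O$. So $Y$ is a retract of an object in the image of $e$. If a morphism $g$ of $\cC'$ has $g_x=0$, then $g|_O=0$ for small $O$, so $g_f=0$, and $g=0$ in $\cC'/\cN'$. Thus $Y\mapsto Y_x$ is faithful on homotopy categories, and $e$ is fully faithful. We conclude since $\cC(\pt)$ is idempotent complete.
\end{proof}

\section{Simple objects and the Liouville class}\label{sec:liouville}

In this section, $\Lambda\subset T^*M$ is a closed $C^0$-Lagrangian and $b=0$.

Shrink a chart $\chi$ so that its image lies over a coordinate ball $O\simeq\bR^n$ of $M$. We regard its source also as a subset of $T^*O\subset T^*M$. Then the diffeomorphisms $\varphi_\nu$ of Theorem~\ref{thm:local} belong to $\Ham_c(T^*M)$, and $Q$ induces an equivalence $\cC_B\simeq\cC_{\chi(B)}$ that transforms $\ms$ by $\chi$. Propositions~\ref{prop:sheaf}(ii) and~\ref{prop:zero} give an equivalence $e_\chi=Q\circ e$ from the constant sheaf with stalk $\cC(\pt)$ to $\cM_\Lambda|_{\Lambda\cap\chi(B)}$. It commutes with translations and with the action of $\SD(\bfk)$. From now on, the choice of $Q$ is part of a chart.

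For $z\in T^*M$, set $\lev_z(G)=\{t\mid(z,t)\in\tms(G)\}$.

\begin{lemma}\label{lem:levels}
Let $G$ be admissible, with $\ms(G)\subset0_M$ near $z=(x;0)$.
\begin{enumerate}
\item Let $H$ have small support and equal $1$ near $z$. For small $\eps$, the object $P=(C_H^\eps G)_x$ satisfies $e(\mu P)\simeq T_\eps\mu G\oplus\mu G[1]$ at $z$.
\item If $\lev_z(G)$ is finite, the germ of $\mu G$ at $z$ has the form $\bigoplus_{c\in\lev_z(G)}e(V_c\otimes T_c\one)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cutoff}, $\ms(C_H^\eps G)\subset0_M\cup\phi^H_\eps(0_M)$. For small $\eps$, this set agrees with $0_M$ over a neighborhood of $x$. Moreover, $C_H^\eps G$ agrees with $\Cone(\tau_\eps(G))$ at $z$. So (i) follows from Proposition~\ref{prop:zero}.

We have $\tms(P)\subset\lev_z(G)+\{0,\eps\}$. In case (ii), Lemma~\ref{lem:finite} and \eqref{eq:point} show that $\mu P$ is a direct sum of objects $V_c\otimes T_c\one$ with $c$ in this set. The same holds for its retracts. As $\eps$ is arbitrary, only $c\in\lev_z(G)$ can occur in $\mu G$.
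\end{proof}

\begin{proposition}\label{prop:transition}
Let $\chi,\chi'$ be charts and $p\in\Lambda\cap\chi(B)\cap\chi'(B')$. Then $e_{\chi'}(\one)\simeq e_\chi(T_c\one[j])$ near $p$, for unique $c\in\bR$ and $j\in\bZ$.
\end{proposition}

\begin{proof}
Write $e_{\chi'}(\one)=e_\chi(Y)$ at $p$. By \eqref{eq:point}, $\Hom(Y,T_cY)$ is $\bfk$ for $c=0$ and is zero otherwise. Take an eye $E_f$ with $f$ equal to a constant $h>0$ near $\chi'^{-1}(p)$, so small that $G=Q^{-1}Q'E_f$ is defined. Then $G$ is tame and bounded, and its germ at $\chi^{-1}(p)$ is $e(Y\oplus T_hY[-1])$.

Let $P$ be given by Lemma~\ref{lem:levels}(i). It is a limit of finite barcodes, and $\mu P$ is a sum of four shifted translates of $Y$. By \eqref{eq:gr} and Lemma~\ref{lem:finite}, $\dim\Hom^0(P,T_aP)\le16$ for all $a$. If a finite barcode $P'$ is $\delta$-interleaved with $P$, then $\Hom^0(P',P')\to\Hom^0(P',T_{4\delta}P')$ factors through $\Hom^0(P,T_{2\delta}P)$. So $P'$ has at most $16$ bars longer than $4\delta$.

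Thus $P$ is a limit of barcodes with at most $16$ bars, and $\tms(P)$ is finite by (F5). As in Lemma~\ref{lem:levels}, the retract $Y$ of a shift of $\mu P$ is a finite sum of objects $V_c\otimes T_c\one$. Since $\Hom(Y,Y)=\bfk$, it is some $T_c\one[j]$. An isomorphism of germs extends to a neighborhood, and uniqueness follows from \eqref{eq:point}.
\end{proof}

\begin{definition}
A germ of $\cM_\Lambda$ is \emph{simple} if it is isomorphic to some $e_\chi(T_c\one[j])$. An admissible object $F\in\cT_\Lambda(M)$ is \emph{simple along $\Lambda$} if all germs of $\mu F$ on $\Lambda$ are simple.

By Proposition~\ref{prop:transition}, simple germs modulo isomorphism and shift of degree form a principal covering of $\Lambda$ for the discrete group $\bR$. The \emph{Liouville class} $\lambda_\bfk(\Lambda)\in H^1(\Lambda;\bR)$ is minus its monodromy.
\end{definition}

\begin{proposition}\label{prop:liouville}
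Let $L$ be a smooth closed connected Lagrangian, and let $\psi=\lim\psi_\nu$ be a $C^0$-symplectic embedding of a neighborhood of $L$ into $T^*M$. Then $\psi(L)$ is a closed $C^0$-Lagrangian, and for every field $\bfk$,
\[
\psi^*\lambda_\bfk(\psi(L))=\lim_\nu\,[\psi_\nu^*\alpha|_L].
\]
\end{proposition}

\begin{proof}
Identify the neighborhood with an open subset of $T^*L$. Cover $\psi(L)$ by finitely many charts $\chi_i=\psi\circ\kappa_i$, where the $\kappa_i$ are cotangent lifts of coordinate charts of $L$. Every subsequence has a further subsequence along which Theorem~\ref{thm:local} holds for all $i$. It suffices to prove the formula along such a subsequence.

Through $\kappa_i$, the functor $Q_{i,\nu}$ transforms $\tms$ by $(w,t)\mapsto(\psi_\nu(w),t+u_{i,\nu}(w))$, where $du_{i,\nu}=\alpha-\psi_\nu^*\alpha$. Let $w\in L$ lie in the overlap of charts $i$ and $i'$. The function $a_\nu=u_{i,\nu}-u_{i',\nu}$ is constant near $w$. Define $c$ by $e_{\chi_i}(\one)\simeq e_{\chi_{i'}}(T_c\one[j])$ at $\psi(w)$.

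Take a small eye $E$ of constant height $h$ near $\kappa_i^{-1}(w)$, and consider
\[
G=Q_{i'}^{-1}Q_iE=\lim Q_{i',\nu}^{-1}Q_{i,\nu}E .
\]
By (F5), each level of $G$ at $\kappa_{i'}^{-1}(w)$ is a limit of points of $\{a_\nu,a_\nu+h\}$. So there are at most two levels. By Lemma~\ref{lem:levels}(ii), both $c$ and $c+h$ are levels. Hence $a_\nu\to c$.

Along a loop in $L$, the constants $c$ at successive changes of chart add up to the monodromy. The corresponding $a_\nu$ add up to $-\oint\psi_\nu^*\alpha$. The formula follows.
\end{proof}

\section{Sheaf quantization of exact $C^0$-Lagrangians}\label{sec:SQ}

In this section, we prove Theorem~\ref{thm:SQ-intro}. Assume that $\lambda_\bfk(\Lambda)=0$, and fix a section of the covering of simple germs. Let $\cL\subset\cM_\Lambda$ be the full subsheaf of objects whose germs have the form $V\otimes Y$, with $V\in\SD(\bfk)$ and $Y$ simple in the chosen class. By \eqref{eq:point}, $\cL$ is a locally constant sheaf of $\SD(\bfk)$-linear categories with stalk $\SD(\bfk)$.

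The space of linear autoequivalences of $\SD(\bfk)$ has $\pi_0=\bZ$, $\pi_1=\bfk^\times$, and no higher homotopy. Its classifying space is a principal $K(\bfk^\times,2)$-bundle over $S^1$, hence a product. So $\cL$ is classified by a pair
\[
(m,\beta)\in H^1(\Lambda;\bZ)\times H^2(\Lambda;\bfk^\times).
\]

We now allow a twist $b\in H^2(M;\bfk^\times)$. By Proposition~\ref{prop:sheaf}(ii), the twisted sheaf $\cM$ is obtained from the untwisted one by regluing with $\pi^*b$. Thus $\cL$ has a twisted version, classified by $(m,\beta+\pi^*b)$, which we denote by the same letter.

Let $\Loc(M;b)$ be the category of locally constant $b$-twisted complexes on $M$, and put $\Loc(M)=\Loc(M;0)$. An object $N\in\Loc(M)$ acts on $\cT(M;b)$ and on $\cM$ by tensor product. Over a ball $O\subset M$, this action factors through $\Loc(O)=\SD(\bfk)$, compatibly with restriction. So $N$ acts on the category $\cL(\Lambda)$ of global sections by tensor product with $\pi^*N$.

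By Proposition~\ref{prop:sheaf}(iii), $\cL(\Lambda)$ is a full subcategory of $\cC_\Lambda$. Morphisms form a sheaf, so \eqref{eq:point} gives
\begin{equation}\label{eq:nochord}
\Hom_\cC(Y,T_cY')=0\qquad(Y,Y'\in\cL(\Lambda),\ c\ne0).
\end{equation}
This takes the place of the absence of Reeb chords.

\subsection{Lifting to the Tamarkin category}

Let $\cS\subset\cT(M;b)$ be the full subcategory of admissible objects $F$ with $\mu F\in\cL(\Lambda)$.

\begin{proposition}\label{prop:lift}
The functor $\mu\colon\cS\to\cL(\Lambda)$ is an equivalence. For $F,G\in\cS$ and $c\ge0$, the morphism $\Hom(F,G)\to\Hom(F,T_cG)$ is an isomorphism.
\end{proposition}

\begin{proof}
By \eqref{eq:gr}, \eqref{eq:nochord}, and Lemma~\ref{lem:finite}, we have $\uHom(F,G)\simeq\Hom_\cC(\mu F,\mu G)\otimes\one$. This proves full faithfulness and the second assertion.

Let $Y\in\cL(\Lambda)$ be represented by an $A_\eps$-module with underlying object $G$. The multiplication $A_\eps\otimes A_\eps\to A_\eps$ has fiber $T_{-\eps}A_\eps[1]$ as a bimodule. So there is an exact triangle $T_{-\eps}Y[1]\to\mu G\to Y$, which splits by \eqref{eq:nochord}. Put $G_0=T_\eps G[-1]$ and $c_j=2^j\eps$. For some $\eps'>0$ and a representative $Y'\in\cC_{\eps'}$ of $Y$, we obtain the case $j=0$ of
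\begin{equation}\label{eq:double}
G_j\otimes A_{\eps'}\simeq Y'\oplus T_{c_j}Y'[-1].
\end{equation}
We construct objects $G_j\in\cT_\Lambda(M;b)$ satisfying \eqref{eq:double} by induction, with $\eps'$ fixed.

Given $G_j$, the complex $\gr_c\uHom(G_j,G_j)$ vanishes unless $c\in\{0,\pm c_j\}$. By Lemma~\ref{lem:finite},
\begin{equation}\label{eq:lowest}
\Hom(G_j,T_cG_j)=0\quad(c<-c_j),\qquad
\Hom(G_j,T_{-c_j}G_j)\simeq\Hom_\cC(\mu G_j,T_{-c_j}\mu G_j).
\end{equation}
Up to shift, $\Hom_{A_{\eps'}}(Y',T_cY')$ is a summand of $\Hom(G_0,T_{c-\eps}G_0\otimes A_{\eps'})$. So the case $j=0$ gives
\begin{equation}\label{eq:negative}
\Hom_{A_{\eps'}}(Y',T_cY')=0\qquad(c<0).
\end{equation}

By \eqref{eq:lowest}, there is a morphism $u\colon T_{c_j}G_j[-1]\to G_j$ such that $\mu u$ is the identity on the common summand $T_{c_j}Y[-1]$. The corresponding entry of the matrix $u\otimes A_{\eps'}$ is invertible, since $\cC_{\eps'}\to\cC$ is conservative. The other three entries vanish by \eqref{eq:negative}. Hence $G_{j+1}=\Cone(u)$ satisfies \eqref{eq:double}. Moreover, $G_j\to G_{j+1}$ induces the identity on $Y'$ and zero on the other summand.

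Therefore $F=\colim_jG_j$ satisfies $F\otimes A_{\eps'}\simeq Y'$. It lies in $\cS$, and $\mu F\simeq Y$.
\end{proof}

\subsection{Behavior at infinity}

Let $\cT_\infty$ be the quotient of $\cT(M;b)$ by the torsion objects. Its morphisms are given by $\colim_c\Hom(F,T_cG)$ \cite[Prop.~6.7]{GS14}. So two objects are isomorphic in $\cT_\infty$ exactly when they are at finite distance. The functor $N\mapsto N\boxtimes\one$ from twisted sheaves on $M$ to $\cT_\infty$ is fully faithful.

\begin{lemma}\label{lem:infinity}
Every admissible object $F$ is isomorphic in $\cT_\infty$ to $N\boxtimes\one$ for some $N\in\Loc(M;b)$.
\end{lemma}

\begin{proof}
Choose $\eps$ such that $F\otimes A_{2\eps}$ is bounded. Then $F\to T_\eps F\to T_\eps F\otimes A_{2\eps}$ factors through a compactly supported object $G$. Let $\iota\colon F'\to F$ be the fiber of $F\to G$. We can write $\tau_\eps\iota=\tau_{2\eps}u$ for some $u\colon F'\to T_{-\eps}F$. Put $w=\iota-\tau_\eps u$ and $G'=\Cone(w)$. Since $\tau_\eps w=0$, the morphism $\tau_\eps(F)$ factors through $G'$. So $F$ is a retract of $G'$ in $\cT_\infty$.

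For $\eps'\le\eps$, we have $w\otimes A_{\eps'}=\iota\otimes A_{\eps'}$. Hence the objects $G'\otimes A_{\eps'}\simeq G\otimes A_{\eps'}$ are supported in a fixed compact set. Since $G'=\colim_jG'\otimes\bfk_{[0,j\eps)}$, it vanishes for $t\ll0$. For $t\gg0$, all the $\tau_{\eps'}(G')$ are isomorphisms, so there $G'$ is the pull-back of a sheaf $N'$ on $M$. For large $a$, the morphism $G'\to N'\boxtimes\bfk_{[a,\infty)}$ has a compactly supported cone, which is torsion. Thus $F$ is a retract of $N'\boxtimes\one$ in $\cT_\infty$. It is therefore isomorphic to $N\boxtimes\one$ for a retract $N$ of $N'$.

Rescaling $t$ by $s>0$ fixes $N\boxtimes\one$, and multiplies both distances and $\ms(F)$ by $s$. Let $s\to0$. By (F5), $\ms(N\boxtimes\one)\subset0_M$, so $N$ is locally constant.
\end{proof}

By Proposition~\ref{prop:lift}, $\cS\to\cT_\infty$ is fully faithful. With Lemma~\ref{lem:infinity}, we obtain a fully faithful, exact, $\Loc(M)$-linear functor
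\[
\Psi\colon\cL(\Lambda)\simeq\cS\longrightarrow\Loc(M;b).
\]

\begin{proposition}\label{prop:onefield}
Assume that $\beta\in\pi^*H^2(M;\bfk^\times)$. Then $m=0$ and $\beta=0$. For $b=0$, the functor $\Psi$ is an equivalence and $\Psi^{-1}(\bfk_M)$ has simple germs. Moreover, $\Lambda\to M$ induces an isomorphism of fundamental groups, and its homotopy fiber is $\bfk$-acyclic.
\end{proposition}

\begin{proof}
Choose $b$ with $\beta+\pi^*b=0$. Then $\cL$ is pulled back from the sheaf on $S^1$ with monodromy $[1]$. So $\bigoplus_{j\in\bZ}\bfk[j]$ defines a global section, and the image of $\Psi$ contains an object $N_0\neq0$.

\emph{$\Psi$ is an equivalence.} Fix $x\in M$. Let $P\in\Loc(M)$ and $P^b\in\Loc(M;b)$ corepresent the stalk at $x$. Thus $P$ is the local system of chains on the fibers of the path fibration. For $N\in\Loc(M;b)$, the projection formula gives $N\otimes P\simeq N_x\otimes P^b$. The image of $\Psi$ is stable under cones, retracts, and the action of $\Loc(M)$. Since $(N_0)_x\ne0$, it contains $V\otimes P^b$ for every $V\in\SD(\bfk)$. A finite cell decomposition of $M$ presents $\bfk_M$ as a finite extension of shifts of $P$. So every $N=N\otimes\bfk_M$ is a finite extension of shifts of $N_x\otimes P^b$, and it lies in the image.

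\emph{The class $m$ vanishes.} Let $N$ be a non-zero cohomology sheaf of $N_0$. The morphism $\bigoplus_{j\in\bZ}N[j]\to\prod_{j\in\bZ}N[j]$ is an isomorphism, so the same holds for $Y=\Psi^{-1}N$. Sums and products in $\cL(\Lambda)$ are computed on stalks. Hence a stalk of $Y$ is a non-zero complex with cohomology in finitely many degrees. Monodromy along a loop $\gamma$ identifies this stalk with its shift by $m(\gamma)$. Thus $m=0$, and $\cL(\Lambda)\simeq\Loc(\Lambda)$.

\emph{The object $N=\Psi(\bfk_\Lambda)$ has rank one.} Let $\Sigma$ be the homotopy fiber of $\Lambda\to M$. We have
\[
H^*(\Sigma;\bfk)\simeq\Hom^*(\bfk_\Lambda\otimes\pi^*P,\bfk_\Lambda)\simeq\Hom^*(N\otimes P,N)\simeq\End^*(N_x).
\]
The diagonal $\Delta\colon P\to P\otimes P$ gives the two middle terms the product $f\cdot g=f\circ(g\otimes\id)\circ(\id\otimes\Delta)$. The linear functor $\Psi$ preserves this product. It corresponds to the cup product on the left and to composition on the right. Hence $\End^*(N_x)$ is graded commutative. As $N\neq0$, the stalk $N_x$ is one-dimensional, and $H^*(\Sigma;\bfk)=\bfk$.

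A twisted local system of rank one trivializes its twist, so $b=0$ and $\beta=0$. Since $\Psi\circ\pi^*\simeq N\otimes(-)$, the functor $\pi^*\colon\Loc(M)\to\Loc(\Lambda)$ is an equivalence, and $\Psi^{-1}(\bfk_M)=\pi^*N^{-1}$ has rank one. In particular, the regular representation of $\pi_1(\Lambda)$ is pulled back from $M$. So $\pi_1(\Lambda)\to\pi_1(M)$ is injective. It is surjective because $\Sigma$ is connected.
\end{proof}

\subsection{Existence and uniqueness}

\begin{theorem}\label{thm:SQ}
Let $\Lambda\subset T^*M$ be a closed exact $C^0$-Lagrangian. Then $\Lambda\to M$ is a homotopy equivalence. For every field $\bfk$, there is an object $F_\Lambda\in\cT(M)$ that is simple along $\Lambda$ and satisfies $d(F_\Lambda,\one_M)<\infty$. It is unique up to translation and isomorphism.
\end{theorem}

\begin{proof}
We check the assumption of Proposition~\ref{prop:onefield} for $\bfk=\bF_p$ by induction on the prime $p$. The group $\bF_2^\times$ is trivial. In general, the composition factors of $\bF_p^\times$ are groups $\bZ/q$ with $q<p$ prime. By induction, $\pi^*$ is an isomorphism on cohomology with these coefficients, and hence with coefficients in $\bF_p^\times$.

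Thus $\Lambda\to M$ is an $\bF_p$-homology equivalence for all $p$. Both spaces are compact topological manifolds, so it is an integral homology equivalence. Then $\pi^*$ is an isomorphism for every coefficient group, and Proposition~\ref{prop:onefield} applies to every field. The homotopy fiber is therefore acyclic over $\bZ$. Since the fundamental groups agree, Whitehead's theorem shows that $\Lambda\to M$ is a homotopy equivalence.

Let $F_\Lambda\in\cS$ correspond to $\bfk_M$ under $\Psi$. It has the required properties. If $F$ is another such object, then $\mu F$ defines a section of the covering of simple germs. As $\Lambda$ is connected, a translate of $F$ lies in $\cS$. Its image under $\Psi$ is $\bfk_M$, so it is isomorphic to $F_\Lambda$.
\end{proof}

\begin{proposition}\label{prop:compare}
In the situation of Proposition~\ref{prop:liouville}, assume that each $\psi_\nu(L)$ is exact. Let $F_\nu$ be a translate of Guillermou's quantization of $\psi_\nu(L)$. If $F=\lim F_\nu$, then $F$ is a translate of $F_{\psi(L)}$.
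\end{proposition}

\begin{proof}
Put $\Lambda=\psi(L)$. Each $F_\nu\otimes A_\eps$ has compact support, so $F$ is admissible. Also $\ms(F)\subset\Lambda$ and $d(F,\one_M)<\infty$.

Take a chart $\chi=\psi\circ\kappa$ at $p\in\Lambda$, and a function $H$ that is supported in $\chi(B)$ and equals $1$ near $p$. Then $Q^{-1}C^\eps_HF=\lim Q_\nu^{-1}C_H^\eps F_\nu$. Near $0$, the terms of this sequence have levels in $\{s_\nu,s_\nu+\eps\}$, for constants $s_\nu$ independent of $\eps$. Pass to a subsequence with $s_\nu\to s\in[-\infty,\infty]$. By (F5) and Lemma~\ref{lem:levels}(ii), the germ of $T_\eps\mu F\oplus\mu F[1]$ at $p$ is a sum of objects $e_\chi(V_c\otimes T_c\one)$ with $c\in\{s,s+\eps\}\cap\bR$. Hence the germ of $\mu F$ is either zero or of the form $e_\chi(V\otimes T_s\one)$.

The sheaf $\cM_\Lambda$ is locally constant, $\Lambda$ is connected, and $F\neq0$. So no germ is zero, and a translate of $F$ lies in $\cS$. Its image under $\Psi$ is $\bfk_M$.
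\end{proof}

In particular, $F_\Lambda$ agrees with Guillermou's sheaf for smooth $\Lambda$, and with the limit objects of \cite[\S7]{AI22}. These objects compute the spectral invariants of \cite{AI22} and \cite{BHS22}.

\section{Arnold-type principle for $C^0$-Lagrangians}\label{sec:arnold}

In this section, we prove Theorem~\ref{thm:arnold}. Let $F_0,F_1\in\cT(M)$ be at finite distance from $\one_M$. There is an isomorphism of $H^*(M;\bfk)$-modules
\[
\colim_{c\to\infty}\Hom^*(F_0,T_cF_1)\simeq H^*(M;\bfk),
\]
canonical up to a non-zero scalar. For a class $y\ne0$, let $\ell(y)$ be the infimum of those $c$ for which $y$ comes from $\Hom^*(F_0,T_cF_1)$. It is finite by the assumption on distances. We define $\Spec(\Lambda_0,\Lambda_1)$ as the set of values of $\ell$ for $F_i=F_{\Lambda_i}$. By Theorem~\ref{thm:SQ}, it is determined up to shift by the sets $\Lambda_0$ and $\Lambda_1$.

\begin{lemma}\label{lem:gap}
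Let $Z_0,Z_1\subset T^*M$ be compact, and let $a\in H^*(M;\bfk)$ vanish on an open neighborhood $O$ of $\pi(Z_0\cap Z_1)$. There is $s>0$, depending only on $Z_0$, $Z_1$, and $O$, such that $\ell(ay)\le\ell(y)-s$ whenever $\ms(F_i)\subset Z_i$ and $ay\ne0$.
\end{lemma}

\begin{proof}
Take a smooth $f\colon M\to[0,1]$ that vanishes near $\pi(Z_0\cap Z_1)$ and equals $1$ outside a compact subset of $O$. Factor $\tau_s$ as
\[
T_{-s}F_1\xrightarrow{u}T_{-sf}F_1\xrightarrow{v}F_1 .
\]
The cone of $v$ has $\ms$ in $(Z_1\cup(Z_1+s\,df))\cap\pi^{-1}(\supp f)$. For small $s$, this set is disjoint from $Z_0$. By (F2), a representative of $y$ in $\Hom^*(F_0,T_cF_1)$ lifts to some $y'\in\Hom^*(F_0,T_cT_{-sf}F_1)$.

The cone of $u$ is supported over a compact subset of $O$, so $a$ acts on it by zero. Hence $ay'$ lifts to $\Hom^*(F_0,T_{c-s}F_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arnold}]
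Put $A=\pi(\Lambda_0\cap\Lambda_1)$. If $A$ were empty, Lemma~\ref{lem:gap} with $a=y=1$ would give $\ell(1)<\ell(1)$. So $r=\cl(A)+1$ is positive, and every product of $r$ classes of positive degree vanishes near $A$.

Take a non-zero product of $\cl(M)$ classes of positive degree. Grouping its factors gives $q=\lfloor\cl(M)/r\rfloor$ classes $a_1,\dots,a_q$ that vanish near $A$ and have non-zero product. By Lemma~\ref{lem:gap},
\[
\ell(1)>\ell(a_1)>\ell(a_2a_1)>\dots>\ell(a_q\cdots a_1).
\]
Therefore $\#\Spec(\Lambda_0,\Lambda_1)\ge q+1\ge(\cl(M)+1)/r$.
\end{proof}

Buhovsky--Humili\`ere--Seyfaddini asked whether their theorem extends to Hausdorff limits of Lagrangians \cite[\S1]{BHS22}. Since the gap in Lemma~\ref{lem:gap} is uniform, we obtain a version for such limits. It does not require the spectral invariants to converge or to stay bounded.

\begin{corollary}
Let $\Lambda_\nu$ be closed exact $C^0$-Lagrangians that converge to a compact set $K\subset T^*M$ in the Hausdorff distance. Assume that each $\Spec(0_M,\Lambda_\nu)$ is covered by $N$ intervals, whose lengths tend to $0$ as $\nu\to\infty$. Then
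\[
N\cdot(\cl(K\cap0_M)+1)\ge\cl(M)+1 .
\]
\end{corollary}

\begin{proof}
The set $A=K\cap0_M$ is non-empty by Theorem~\ref{thm:arnold}. Take $a_1,\dots,a_q$ as above, all vanishing on an open set $O\supset A$. Choose a compact neighborhood $Z_1$ of $K$ with $Z_1\cap0_M\subset O$, and let $Z_0=0_M$. For large $\nu$, Lemma~\ref{lem:gap} gives $q+1$ points of $\Spec(0_M,\Lambda_\nu)$ at mutual distance at least $s$, with $s>0$ independent of $\nu$. Hence $N\ge q+1$.
\end{proof}

\end{document}
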